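# Higgs bundles and the Bethe ansatz: equivariant intersection numbers in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the formula of Moore, Nekrasov and Shatashvili, which expresses the equivariant volume of the moduli space of Higgs bundles as a sum over the Bethe roots of the one-dimensional Bose gas. More generally, we calculate the equivariant integrals of all tautological classes on the moduli spaces of stable parabolic $SL_r$-Higgs bundles, for any rank, genus and number of marked points. Each marked point contributes a Bethe wave function, as predicted by Gerasimov and Shatashvili. The proof combines wall-crossing, Hecke correspondences and Fourier analysis.

## 1. Introduction

Fix a compact Riemann surface $C$ of genus $g$, a reduced divisor $D=p_1+\dots+p_n$ with $n\ge0$, and integers $r\geq2$ and $d$. Set
$$V=\{x\in\mathbb R^r:\textstyle\sum x_i=0\},\qquad \mathfrak a=\{x\in V: x_1>\dots>x_r>x_1-1\}.$$
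To a *regular* system of weights $c=(c^1,\dots,c^n)\in\mathfrak a^n$ (cf. §2.1) one associates the smooth moduli space $M(c)$ of stable strongly parabolic Higgs bundles of rank $r$, with fixed determinant of degree $d$ and traceless Higgs field. For $n=0$, regularity means $\gcd(r,d)=1$, and $M(c)$ is Hitchin's moduli space.

The space $M(c)$ is in general not compact, but rescaling the Higgs field is a $\mathbb C^*$-action with projective fixed locus. Equivariant integrals are thus defined by localization [HP]:
$$\int_{M(c)}f=\sum_{Z\subset M(c)^{\mathbb C^*}}\int_Z\frac{f|_Z}{\mathrm{eu}(N_Z)}.$$
We specialize the equivariant parameter to a real number $\tau>0$. The *equivariant volume* is $\int e^{\omega_c}$, where $\omega_c$ is the equivariant symplectic class (cf. §2.2).

**Notation:** We write $x_{ij}=x_i-x_j$, $\Lambda=V\cap\mathbb Z^r$ and $\Lambda^*=\{\lambda\in V:\lambda_{ij}\in\mathbb Z\}$. Let $\Lambda^*_+$ be the set of strictly decreasing $\lambda\in\Lambda^*$, and let $\rho\in\Lambda^*_+$ be given by $\rho_{i,i+1}=1$. For $\lambda\in\Lambda^*_+$, the *Bethe equations*
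$$u_i+2\sum_j\arctan(u_{ij}/\tau)=2\pi\lambda_i,\qquad i=1,\dots,r,\tag{1}$$
have a unique solution $u\in V$. Denote by $\mathsf G_\lambda$ the determinant of the quadratic form $|v|^2+\sum_{i<j}2\tau v_{ij}^2/(\tau^2+u_{ij}^2)$ on $V$, and set
$$\Psi_\lambda(a)=\sum_{w\in S_r}e^{-\mathrm i\langle a,wu\rangle}\prod_{j<k}\Big(1+\frac{\mathrm i\tau}{(wu)_{jk}}\Big).$$

We prove that for $2g-2+n>0$ the volume is given by the absolutely convergent series
$$\int_{M(c)}e^{\omega_c}=\frac{r^g}{\tau^{(r-1)(g-1)}}\sum_{\lambda\in\Lambda^*_+}\frac{e^{-2\pi\mathrm i d(\lambda-\rho)_r}\;\mathsf G_\lambda^{\,g-1}\;\Psi_\lambda(c^1)\cdots\Psi_\lambda(c^n)}{\prod_{j<k}u_{jk}^{2g-2}\,(\tau^2+u_{jk}^2)^{g-1+n}}.\tag{2}$$
This is a special case of Theorem 3.1, which allows an arbitrary tautological class under the integral.

The proof passes through a functional $\mathcal T$, defined as a sum of contour integrals indexed by the Harder–Narasimhan types of parabolic *bundles*. The components of $M(c)^{\mathbb C^*}$ are moduli spaces of chains. Varying their stability condition until they become empty, we show that $\mathcal T$ calculates the integrals over $M(c)$.

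Next, we show that the jumps of the terms of $\mathcal T$ cancel in pairs when $c$ crosses a wall. We may thus move $c$ freely, and this gives $\mathcal T$ an affine Weyl group symmetry, in which the translations act through the Bethe equations.

Finally, a functional with this symmetry is determined by the terms coming from sums of line bundles, and these are evaluated by Poisson summation.

### 1.1. Remarks

For $n=0$, formula (2) was derived from a path integral by Moore, Nekrasov and Shatashvili in 1997 [MNS], up to normalization and the phase recording the degree. Gerasimov and Shatashvili [GS] argued that the wave functions of this gauge theory are the functions $\Psi_\lambda$; see also [NS]. These predictions are the Higgs analogue of Witten's formulas for moduli of bundles [W], which were proved by Jeffrey and Kirwan [JK] and Meinrenken [Me].

In rank 2 with $n=0$, the equivariant intersection numbers were calculated as residues by Chiarello, Hausel and Szenes [CHS]. Trapeznikova [T2] recently found residue formulas for equivariant Euler characteristics in ranks 2 and 3 with $n=1$, using wall-crossing for parabolic triples.

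In arbitrary rank, the closest result is the equivariant Verlinde formula. It was proposed by Gukov and Pei [GP], and proved by Halpern-Leistner [HL] and by Andersen, Gukov and Pei [AGP] using the index theorem of Teleman and Woodward [TW]. This is a finite Bethe sum in $K$-theory, and the prediction of [MNS] is its formal limit at large level. We do not know of a rigorous treatment of this limit, and our proof does not use the index theorem.

Combining wall-crossing with Weyl antisymmetry and the Hecke correspondence is a technique of Szenes and Trapeznikova [ST]. The first step of Lemma 3.4 is a calculation from [T1]. The shape of $\mathcal T$ is that of non-abelian localization [W, TW].

### 1.2. The formula for rank 2

Let $r=2$, $d=1$, $n=0$ and $g\ge2$. Set
$$y(x)=x+2\log\frac{\tau+x}{\tau-x},\qquad \Omega=\frac{(2y'(x))^g\,dx}{\big(\tau x^2(x^2-\tau^2)\big)^{g-1}\,4\sinh(y(x)/2)}.$$
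The form $\Omega$ is meromorphic on $\mathbb C$. Its poles are $0$, $\pm\tau$ and the points $\pm\mathrm iu_{12}$ given by (1). By the residue theorem, the right-hand side of (2) equals $\sum_{x=0,\pm\tau}\operatorname{Res}\Omega$, an expression of the kind found in [CHS]. For $g=2$ it is
$$\frac1{12\tau^3}+\frac1{\tau^4}+\frac2{\tau^5}-\frac{16}{\tau^6}+e^{-\tau/2}\Big(\frac6{\tau^5}+\frac{16}{\tau^6}\Big).$$
The first four terms are the contribution of the moduli space of stable bundles, an intersection of two quadrics in $\mathbb P^5$. In higher rank, the functional $\mathcal T$ replaces this use of the residue theorem.

### 1.3. Contents of the paper

In §2 we collect the facts we need on moduli spaces, Bethe equations and residues. In §3 we state Theorem 3.1 and define $\mathcal T$. Both wall-crossing arguments are in §4, and the symmetries of $\mathcal T$ are derived in §5. In §6 we complete the proof and determine to what order the volume is independent of the degree.

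## 2. Preliminaries

### 2.1. Parabolic bundles and Higgs fields

A *type* $t$ consists of a rank, a degree, and subsets $J^1,\dots,J^n\subset\{1,\dots,r\}$ with $\operatorname{rk}t$ elements each. A parabolic bundle of type $t$ has this rank and degree, and carries a full flag at each $p_k$ whose steps are labelled by $J^k$ in increasing order. Its slope is
$$\mu(t)=\Big(\deg t+\sum_k\sum_{i\in J^k}c^k_i\Big)\Big/\operatorname{rk}t.$$
Subbundles and quotients inherit types, and stability is defined using $\mu$. The sheaf $\mathrm{ParHom}$ consists of the maps which send the step labelled $i$ into the span of the steps labelled $\le i$.

Two types are *disjoint* if their subsets are disjoint at each $p_k$; they then have a sum. Let $t_0$ be the type of rank $r$ and degree $d$. We call $c\in V^n$

* *regular* if $\mu(t')\ne\mu(t'')$ whenever $t'+t''=t_0$;
* *generic* if $\mu(t')\ne\mu(t'')$ for all disjoint $t',t''$.

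Both conditions remove a locally finite set of hyperplanes. For $n\ge1$, such a hyperplane determines the subsets of $t'$ and $t''$, up to exchanging the two types. The components of the regular set in $V^n$ are called *chambers*; note that they are not confined to $\mathfrak a^n$.

For $n\ge1$ and generic $c\in\mathfrak a^n$, the stable bundles of type $t$ form a smooth projective, possibly empty, fine moduli space $P(t)$ [MS]. Here the determinant is not fixed.

The points of $M(c)$ are parabolic bundles $E$ of type $t_0$ with fixed determinant, together with a traceless map $\phi:E\to E\otimes K(D)$ whose residues strictly lower the flags. Stability is tested on $\phi$-invariant subbundles. For the construction and smoothness of $M(c)$ and the projectivity of its fixed locus, see [Y].

### 2.2. Tautological classes

Choose a symplectic basis $\alpha_1,\dots,\alpha_{2g}$ of $H^1(C)$, with $\alpha_s\alpha_{s+g}=[\mathrm{pt}]$. We regard a symmetric polynomial $q$ on $V$ as a translation-invariant polynomial on $\mathbb R^r$, and evaluate it on the Chern roots of the universal bundle $U$:
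$$q(U)=q_{(0)}+\sum_sq_{(\alpha_s)}\alpha_s+q_{(2)}[\mathrm{pt}].$$
Let $x^k\in H^2\otimes V$ be the projection of the vector of first Chern classes of the flag lines at $p_k$. These classes depend only on $\mathbb P(U)$, so they are canonically equivariant. We give the Higgs field the weight $\tau$.

Let $\mathcal A$ be the free graded-commutative $\mathbb C$-algebra on the coordinates of the $x^k$ and the Künneth components of the power sums of degrees $2,\dots,r$. For $n=0$, these classes generate the $\mathrm{Jac}[r]$-invariant part of the cohomology [Ma]. With $Q(x)=\langle x,x\rangle/2$ and $a\in V^n$, we set
$$\omega_a=-Q_{(2)}-\sum_k\langle a^k,x^k\rangle .$$

Let $\mathrm{Jac}_T=\mathrm{Jac}(C)\otimes\Lambda$, and let $\sum_s\zeta_s\alpha_s$, with $\zeta_s\in H^1(\mathrm{Jac}_T)\otimes V$, be the vector of Chern classes of its Poincaré bundles. For a symmetric operator $H$ on $V$, put $\theta(H)=\sum_{s\le g}\langle\zeta_s,H\zeta_{s+g}\rangle$. Since $\Lambda$ has discriminant $r$,
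$$\int_{\mathrm{Jac}_T}e^{\theta(H)}=(r\det H)^g.\tag{3}$$
For $x,\delta\in V_{\mathbb C}$ and $w\in S_r^n$, the *abelianization* $f^{ab}(x,\delta,w)\in H^*(\mathrm{Jac}_T)$ of $f\in\mathcal A$ is obtained by using the Chern roots $x+\sum\zeta_s\alpha_s+\delta[\mathrm{pt}]$:
$$x^k\mapsto w_kx,\quad q_{(0)}\mapsto q(x),\quad q_{(\alpha_s)}\mapsto\partial_{\zeta_s}q(x),\quad q_{(2)}\mapsto\partial_\delta q(x)-\theta(\mathrm{Hess}\,q(x)).$$

### 2.3. The Bethe map

On the tube $|\mathrm{Re}\,x|<\tau/2$ in $V_{\mathbb C}$, define the $S_r$-equivariant map
$$y_i(x)=x_i+\sum_j\log\frac{\tau+x_{ij}}{\tau-x_{ij}}.$$
Its derivative $\mathsf H(x)$ is the symmetric operator with quadratic form
$$\langle v,v\rangle+\sum_{i<j}\frac{2\tau\, v_{ij}^2}{\tau^2-x_{ij}^2}.$$
Equations (1) read $y(\mathrm iu)=2\pi\mathrm i\lambda$, and $\mathsf G_\lambda=\det\mathsf H(\mathrm iu)$.

Let $\mathcal G$ be the space of functions $G$ which are holomorphic on some tube $|\mathrm{Re}\,x|<\varepsilon$ and for which all the norms
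$$\|G\|_{\varepsilon,N}=\sup_{|\mathrm{Re}\,x|<\varepsilon}(1+|x|)^N|G(x)|$$
are finite. A functional on $\mathcal G$ is *continuous* if, for every small $\varepsilon$, it is bounded by a multiple of some $\|\cdot\|_{\varepsilon,N}$. For $\beta\in C_c^\infty(V)$, the function $\widehat\beta(x)=\int\beta(a)e^{-\langle a,x\rangle}da$ lies in $\mathcal G$.

**Lemma 2.1.**

1. *The map $y$ is a diffeomorphism of $\mathrm iV$, and $G\mapsto G\circ y$ is an automorphism of $\mathcal G$ which preserves continuity of functionals.*
2. *The ratios $y_{ij}/x_{ij}$ are positive on $\mathrm iV$. They and their inverses are holomorphic and bounded on a thin tube.*
3. *A continuous functional vanishing on all $\widehat\beta$ is zero.*

*Proof.* (1) This is the convexity argument of Yang and Yang [YY]. On $\mathrm iV$, the operator $\mathsf H$ is real and $\mathsf H\ge1$. Near $\mathrm iV$, both $y-x$ and its derivatives are bounded. Hence $\mathrm{Re}\langle\mathsf Hv,\bar v\rangle\ge|v|^2/2$ on a thin tube, and $y$ is bi-Lipschitz there. It follows that $y$ maps $\mathrm iV$ onto itself, and that the image of any thin tube lies between two tubes.

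(2) The ratio is the average of $1+\sum_k2\tau/(\tau^2-(v-x_k)^2)$ over the segment $v\in[x_j,x_i]$.

(3) Each $G\in\mathcal G$ is the transform of a smooth function whose derivatives all decay at a fixed exponential rate. The transforms of its smooth truncations converge to $G$ in all the norms of a thinner tube. ∎

### 2.4. Jeffrey–Kirwan residues

We recall these following [BV]. Let $\Pi$ be a set of $m$ elements, and let $V_\Pi=\mathbb R^\Pi/\mathbb R(1,\dots,1)$. For $\eta\in V_\Pi^*$ and $S\subset\Pi$, put $\eta_S=\sum_{b\in S}\eta_b$. We call $\eta$ *regular* if $\eta_S\ne0$ for all proper nonempty $S$.

Let $R$ be a rational function with poles on real hyperplanes $z_b-z_{b'}=\mathrm{const}$, and let $\nu\in V_\Pi$ avoid them. We define a distribution in $\eta$ by
$$I_\nu(R)(\eta)=\int_{\nu+\mathrm iV_\Pi}R(z)e^{-\langle\eta,z\rangle}dz,\qquad dz=\prod_{b\neq b_0}\frac{d(z_b-z_{b_0})}{2\pi\mathrm i}.$$

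Now let $\prec$ be a total order on $\Pi$, and let $F$ be a power series divided by a product of differences $z_b-z_{b'}$. For regular $\eta$, set
$$\mathrm{JK}^\prec_\eta(F)=I_\nu(F_{1-m})(\eta),$$
where $F_{1-m}$ is the homogeneous part of degree $1-m$, and $\nu$ is strictly increasing for $\prec$.

**Lemma 2.2.**

1. *$\mathrm{JK}^\prec_\eta(F)$ is locally constant in $\eta$. It vanishes if there is a subset $S$ with $\eta_S>0$ such that $b\succ b'$ for every pole $z_b=z_{b'}$ of $F$ with $b\in S$ and $b'\notin S$.*
2. *At a general point $\eta$ of the wall $\eta_S=0$, the value on the side $\eta_S<0$ minus the value on the side $\eta_S>0$ is*
$$\mathrm{JK}^\prec_{\eta|S}\,\mathrm{JK}^\prec_{\eta|\Pi\setminus S}\operatorname{Res}_v F(z+v1_S).$$
*Here $\operatorname{Res}_v$ is the coefficient of $v^{-1}$, the denominators being expanded for large $v$.*
3. *Suppose that the poles of $R$ lie on the hyperplanes $z_b-z_{b'}\in\{0,\pm\tau\}$, and that $\nu$ is small with distinct coordinates. Then, on the regular set,*
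$$I_\nu(R)(\eta)=\sum_{\xi\in\mathbb Z^\Pi/\mathbb Z}\mathrm{JK}^{\prec}_\eta\big(R(z-\tau\xi)\,e^{-\langle\eta,z-\tau\xi\rangle}\big),$$
*where $\prec$ is the lexicographic order of the pairs $(\xi_b,\nu_b)$.*

*Proof.* View the poles as the edges of a graph on $\Pi$. By partial fractions, which introduce no new poles, it suffices to treat two cases.

Suppose that the graph is disconnected. Then the transform is supported on a wall, so it vanishes at regular $\eta$, as do all the residues $\mathrm{JK}^\prec_\eta$. The expression in (2) vanishes as well: either the graph is disconnected on $S$ or on its complement, or no denominator involves $v$.

Otherwise, the fraction is $\prod_k(\ell_k-a_k)^{-n_k}$ with $n_k\ge1$, where the $\ell_k$ are the edges of a spanning tree, oriented so that $\ell_k(\nu)>a_k$. Write $\eta=\sum\eta_k\ell_k$. The transform is the product of the one-variable residues if all $\eta_k<0$, and zero otherwise. This gives (1). It also gives (3), in which only the common zero of the factors contributes. In (2), both sides vanish unless exactly one edge joins $S$ to its complement, and then they agree. ∎

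## 3. Main result and the sum over splittings

### 3.1. Main result

Set $\Delta(x)=\prod_{i<j}(x_j-x_i)$ and $\mathsf E(x)=\tau^{r-1}\prod_{i\ne j}(\tau+x_{ij})$. For $f\in\mathcal A$, let
$$\Phi_f(x,\delta)=\Big(\mathsf E(x)\prod_{i\neq j}x_{ij}\Big)^{1-g}\sum_{w\in S_r^n}\ \prod_{k=1}^n\frac{e^{-\langle c^k,w_kx\rangle}}{\Delta(w_kx)\prod_{i<j}(\tau+(w_kx)_{ij})}\int_{\mathrm{Jac}_T}f^{ab}(x,\delta,w)\,e^{\theta(\mathsf H(x))}.$$
This is a polynomial in $\delta$. Write any such polynomial as $\Phi=\sum_m\Phi_m(x)\delta^m$ in orthonormal coordinates on $V$, regard $x$ as a function of $y$, and define
$$\mathrm{ev}_\lambda\Phi=e^{-2\pi\mathrm id(\lambda-\rho)_r}\sum_m\partial_y^m\Big(\frac{\Phi_m}{\det\mathsf H}\Big)\Big|_{y=2\pi\mathrm i\lambda}.$$

**Theorem 3.1.** *Let $g,n\geq0$, let $c\in\mathfrak a^n$ be regular, and let $f\in\mathcal A$. Then for every $\tau>0$,*
$$\int_{M(c)}f\,e^{\omega_c}=\lim_{\varepsilon\to0^+}\sum_{\lambda\in\Lambda^*_+}\mathrm{ev}_\lambda\big(e^{\varepsilon\langle x,x\rangle}\Phi_f\big).$$

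The Bethe roots $x$ are imaginary, so $e^{\varepsilon\langle x,x\rangle}$ is a Gaussian factor, as in [W].

**Corollary 3.2.** *If $2g-2+n>0$, then (2) holds.*

*Proof.* Take $f=1$ and use (3). By Lemma 2.1, $|u_{ij}|\ge\mathrm{const}\cdot|\lambda_{ij}|$, and $\mathsf G_\lambda$ and $\Psi_\lambda$ are bounded. The terms are thus $O\big(\prod_{i<j}\lambda_{ij}^{-2}\big)$, and we may set $\varepsilon=0$. ∎

### 3.2. Reduction to twisted Higgs fields

Assume that $n\ge2$ and that $c\in\mathfrak a^n$ is generic. Fix vectors $a^2,\dots,a^n\in V$ and a line bundle $L$ with $\deg L>2g-2+n$. Let $M_L(c)$ be defined in the same way as $M(c)$, but with a traceless map $\phi:E\to E\otimes L$ subject to no condition at the flags. This space is smooth, by the slope argument recalled in §4.1.

Let $\widetilde{\mathcal A}=\mathcal A\otimes_{\mathbb C[x^1]}\mathcal G$, with $S_r$ acting by permuting the coordinates of $x^1$. For $F=fG\in\widetilde{\mathcal A}$, set
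$$\Phi^L_F=\frac{G(x)\prod_{i\ne j}x_{ij}^{1-g}}{\mathsf E(x)^{\deg L+1-g}}\sum_{w\in S_r^n,\ w_1=1}\frac{e^{-\sum_{k\ge2}\langle a^k,w_kx\rangle}}{\prod_k\Delta(w_kx)}\int_{\mathrm{Jac}_T}f^{ab}e^{\theta(\mathsf H)},$$
$$\mathcal B(F)=\sum_{\lambda\in\Lambda^*,\ \Delta(\lambda)\ne0}\mathrm{ev}_\lambda\Phi^L_F.$$
By Lemma 2.1, $G\mapsto\mathcal B(fG)$ is a tempered distribution on $\mathrm iV$. In particular, it is continuous on $\mathcal G$.

**Proposition 3.3.** *Let $\beta\in C_c^\infty(V)$ be such that $a=(a^1,\dots,a^n)$ lies in the chamber of $c$ for all $a^1\in\operatorname{supp}\beta$. Then*
$$\int_V\beta(a^1)\Big(\int_{M_L(c)}fe^{\omega_a}\Big)da^1=\mathcal B(f\widehat\beta).\tag{4}$$

*Proof that Proposition 3.3 implies Theorem 3.1.* Fix $a$ in the chamber of $c$. The function $G_\varepsilon=e^{-\langle a^1,x\rangle+\varepsilon\langle x,x\rangle}$ is the transform of a Gaussian density concentrating at $a^1$. Split this density by a cutoff function into a part to which (4) applies, and a part tending to zero in the Schwartz space. We obtain
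$$\int_{M_L(c)}fe^{\omega_a}=\lim_{\varepsilon\to0^+}\mathcal B(fG_\varepsilon).\tag{5}$$

Now take $D$ and $c$ as in the theorem, and add two auxiliary marked points. The vector $a=(c,0,0)$ is regular, so we may choose a generic $\tilde c\in\mathfrak a^{n+2}$ in its chamber. Let $L=K(D+D')$, where $D'$ consists of three unmarked points.

Let $\widetilde M\to M(c)$ be the bundle of full flags at the two auxiliary points. It is the zero locus in $M_L(\tilde c)$ of the section
$$\phi\bmod\{\text{strongly parabolic fields with poles on }D\}$$
of an equivariant vector bundle with Euler class
$$\mathsf E(x^1)^{3}\prod_{k\le n}\frac{\mathsf E(x^k)}{\prod_{i<j}(\tau+x^k_{ij})}.$$
The section is transversal, since $\widetilde M$ is smooth of the expected dimension.

Multiply $f$ by this Euler class and, for each auxiliary point, by $\Delta(x^k)/r!$, which has integral 1 on the flag variety. Then the left-hand side of (5) becomes $\int_{M(c)}fe^{\omega_c}$. On the right-hand side, the auxiliary points drop out, and collecting the $S_r$-orbits in $\Lambda^*$ gives the sum in the theorem. ∎

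We keep the assumptions of this subsection until the end of §6.1.

### 3.3. The sum over splittings

A *splitting* $\Pi$ of a type $t$ is a set of pairwise disjoint types $b$, called *blocks*, with sum $t$. Let $Z_\Pi=\prod_{b\in\Pi}P(b)$, with universal bundles $U_b$ and projection $\mathrm{pr}:Z_\Pi\times C\to Z_\Pi$.

We shift the Chern roots and the flag classes of $U_b$ by a variable $z_b$, and put $U=\bigoplus U_b$. For a virtual bundle $X$ with roots shifted by $v$, the Euler class is $\sum_kc_k(X)v^{\operatorname{rk}X-k}$.

Let $\Pi$ be a splitting of $t_0$. We embed $V_\Pi$ in $V$ using the labels at $p_1$. Then $x^1$ equals $z$ plus a nilpotent class, so $F\in\widetilde{\mathcal A}$ defines a function of $z$ with values in $H^*(Z_\Pi)$. Set
$$N_\Pi=-\sum_{b\ne b'}R\mathrm{pr}_*\mathrm{ParHom}(U_b,U_{b'}),\qquad W=R\mathrm{pr}_*(\mathrm{End}_0U\otimes L)\,e^\tau,$$
$$\Omega_\Pi=\frac{[\det]\,\exp\omega_{(0,a^2,\dots,a^n)}}{\mathrm{eu}(N_\Pi)\,\mathrm{eu}(W)},$$
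where $[\det]$ is the pull-back of the class of a point of $\mathrm{Pic}^d(C)$. The poles of $\Omega_\Pi$ lie on the hyperplanes $z_b-z_{b'}\in\{0,\pm\tau\}$.

**Definition:** We set
$$\mathcal T_\Pi(F)=\int_{\nu+\mathrm iV_\Pi}\int_{Z_\Pi}F\,\Omega_\Pi\,dz,\qquad\mathcal T(F)=\sum_\Pi\mathcal T_\Pi(F),$$
where $\nu$ is small and its coordinates are ordered like the slopes $\mu(b)$.

The choice of $\nu$ is immaterial by Cauchy's theorem. A different choice of the $U_b$ translates $z$ by a nilpotent class, which does not change the integral either.

For $\gamma\in\mathbb Z^r$, let $\sigma_\gamma$ be the automorphism of $\mathcal A$ which sends $q_{(2)}$ to $q_{(2)}+\partial_\gamma q(x^1)$ and fixes the other generators. The operators
$$\mathsf S_\gamma F=e^{-\langle\gamma,y(x^1)\rangle}\sigma_\gamma F$$
define an action of $\mathbb Z^r$ on $\widetilde{\mathcal A}$.

**Lemma 3.4.** *Let $v_1,\dots,v_r$ be the classes of the flag lines of $U$ at $p_1$. Suppose that $\operatorname{ch}U$ is changed by $[\mathrm{pt}]\sum_i\gamma_ie^{v_i}$, while all flag classes are kept. Then $Fe^{\omega_a}/\mathrm{eu}(W)$ changes into $(\mathsf S_\gamma F)e^{\omega_a}/\mathrm{eu}(W)$.*

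*Proof.* For a power sum $q$, the class $q(U)$ changes by $[\mathrm{pt}]\,\partial_\gamma q(v)$. Since $[\mathrm{pt}]^2=0$ and $[\mathrm{pt}]\,q(U)=[\mathrm{pt}]\,q(v)$, the Leibniz rule extends this to all symmetric $q$ (cf. [T1, §4.4]). Hence $F$ becomes $\sigma_\gamma F$, and $\omega_a$ changes by $-\langle\gamma,x^1\rangle$.

Taking $q=\sum e^{v_i-v_j}$, we see that $1/\mathrm{eu}(W)$ is multiplied by
$$\prod_{i\ne j}(\tau+x^1_{ij})^{\gamma_j-\gamma_i}=e^{-\langle\gamma,\,y(x^1)-x^1\rangle}.\qquad∎$$

**Lemma 3.5.** *The series $\mathcal T(fG)$ converges absolutely and is a continuous functional of $G$.*

*Proof.* Every splitting arises from one of finitely many by tensoring each $U_b$ with some $\mathcal O(\gamma_bp_1)$, where $\gamma\in V_\Pi\cap\Lambda$. This leaves $Z_\Pi$ unchanged. It changes $\mathrm{eu}(N_\Pi)$ by a sign, since the new factors for $(b,b')$ and $(b',b)$ cancel up to sign. By Lemma 3.4, the integrand then equals $e^{-\langle\gamma,y(z)\rangle}$ times a polynomial in $\gamma$.

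The vector of slopes is $\mu=\gamma+O(1)\in V_\Pi$. Take $\nu=\varepsilon\mu/|\mu|$. Since $\mathsf H\ge1$ on $\mathrm iV$, for small $\varepsilon$ we have on the contour
$$\mathrm{Re}\langle\gamma,y(z)\rangle\ge\varepsilon|\gamma|/2-O(1).$$
The differences of slopes are bounded away from zero, so $|z_b-z_{b'}|\ge\mathrm{const}/|\mu|$ there. Thus, for some $N$,
$$|\mathcal T_\Pi(fG)|\le\mathrm{const}\cdot(1+|\gamma|)^Ne^{-\varepsilon|\gamma|/2}\,\|G\|_{2\varepsilon,N}.\qquad∎$$

We will show that both sides of (4) are equal to $\mathcal T(f\widehat\beta)$.

## 4. Wall-crossing

### 4.1. Wall-crossing in moduli spaces of chains

A *chain* of type $\kappa=(t_l)_{l\in\mathbb Z}$ consists of parabolic bundles $E_l$ of pairwise disjoint types $t_l$, almost all zero, and of arbitrary maps $E_l\to E_{l+1}\otimes L$. Given real numbers $s_l$, we define its slope $\mu_s(\kappa)$ by adding $s_l\operatorname{rk}E_l$ to the parabolic degree of $E_l$. Stability is tested on subchains.

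The *walls* for $\kappa$ are the hyperplanes $\mu_s(\kappa')=\mu_s(\kappa'')$ in the space of pairs $(c,s)$, where $\kappa=\kappa'+\kappa''$. Off the walls, the stable chains have a projective fine moduli space $\mathcal C(\kappa)$. Indeed, we may take $(c,s)$ rational and realize $s_l$ as a twist and a parabolic weight of $E_l$ at one further point. After enlarging $L$, this makes $\mathcal C(\kappa)$ a closed subscheme of the $\mathbb C^*$-fixed locus in one of the moduli spaces of [Y].

The groups $\mathrm{Ext}^i(A'',A')$ for two chains are the hypercohomology groups of
$$\bigoplus_l\mathrm{ParHom}(E''_l,E'_l)\to\bigoplus_l\mathrm{Hom}(E''_l,E'_{l+1}\otimes L).$$
We will assume that
$$s_{l+1}-s_l<\deg L-2g+2-n\quad\text{for all }l.\tag{6}$$
Then $\mathrm{Ext}^2(A'',A')=0$ for semistable chains of equal slope. Indeed, a nonzero element of the Serre dual group is a collection of maps $E'_{l+1}\to E''_l\otimes KL^{-1}$ commuting with the chain maps. By (6), its saturated image in $A''$ has larger slope than its coimage in $A'$, which contradicts semistability. In particular, $\mathcal C(\kappa)$ is smooth of the expected dimension.

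By an *invariant class* we mean a formal series in the flag classes and the Künneth components of the $\operatorname{ch}U_l$, which is formally unchanged when all the $U_l$ are twisted by one line bundle from the base. For such an $f$, let $f(v)$ be its value on $U'e^v\oplus U''$.

**Lemma 4.1.** *Let $(c,s)$ cross a wall at a point which lies on no other wall and satisfies (6). Consider the decompositions $\kappa=\kappa'+\kappa''$ defining this wall, ordered so that $\mu_s(\kappa')<\mu_s(\kappa'')$ on the side marked $-$. Then for an invariant class $f$,*
$$\int_{\mathcal C^-(\kappa)}f-\int_{\mathcal C^+(\kappa)}f=\sum_{\kappa',\kappa''}\operatorname{Res}_v\int_{\mathcal C(\kappa')\times\mathcal C(\kappa'')}\frac{f(v)}{\mathrm{eu}(N'e^v)\,\mathrm{eu}(N''e^{-v})},$$
*where $N'=\mathrm{Ext}^1(A'',A')$ and $N''=\mathrm{Ext}^1(A',A'')$.*

*Proof.* We follow [Th, §3] and [EG]. A strictly semistable chain on the wall has exactly two stable factors, $A'$ and $A''$. The groups $\mathrm{Hom}$ and $\mathrm{Ext}^2$ between them vanish, so $N'$ and $N''$ are vector bundles. Stability bounds the degrees of the subchains $A'_{\ge l}$ and $A''_{\ge l}$ from above, and their sum is fixed. Hence only finitely many decompositions occur.

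The complement of $\mathcal C^+$ in $\mathcal C^-$ is the disjoint union of the spaces $\mathbb P(N')$ of nonsplit extensions with subobject $A'$. The normal bundle of $\mathbb P(N')$ is $N''\otimes\mathcal O(-1)$. The same statements hold with the two sides exchanged. If $N'$ or $N''$ is zero, the contribution of the decomposition is given by the formula for integration over a projective bundle, which is the stated residue.

Otherwise, blow up $\mathbb P(N')$. The exceptional divisor is the fibre product $Y=\mathbb P(N')\times\mathbb P(N'')$, with inclusion $\iota$, hyperplane classes $h',h''$, and $Y|_Y=-h'-h''$. The kernel $U^+$ of $U^-\to\iota_*U''$ is a family of chains stable on the side $+$, and it identifies our blow-up with the blow-up of $\mathcal C^+$ along $\mathbb P(N'')$. We have
$$\operatorname{ch}U^--\operatorname{ch}U^+=\iota_*\big(\operatorname{ch}U''\cdot(1-e^{-Y})/Y\big),$$
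and similarly for the flag lines. The two families restrict to $U'e^{h'}+U''$ and $U'e^{h'}+U''e^{-Y}$ on $Y$. The Leibniz rule and the invariance of $f$ now give
$$f(U^-)-f(U^+)=-\iota_*\frac{f(h')-f(-h'')}{h'+h''}.$$

Write the integrals over the two projective fibres as residues in $h'$ and $h''$, and expand in the region $|h'|\ll|h''|$. The term with $f(h')$ contributes zero, and the term with $f(-h'')$ gives the stated residue, with $v=-h''$. ∎

### 4.2. Integrals over chains

A splitting $\Pi$ of $\kappa$ is a choice of a splitting of each nonzero $t_l$. Let $\xi_b$ be the level $l$ of the block $b$, and order the blocks lexicographically by $(\xi_b,\mu(b))$. Set
$$\eta_b=\operatorname{rk}b\cdot\big(\mu(b)+s_{\xi_b}-\mu_s(\kappa)\big),$$
$$N_\Pi^\kappa=-\sum_{b\ne b',\ \xi_b=\xi_{b'}}R\mathrm{pr}_*\mathrm{ParHom}(U_b,U_{b'})+\sum_{\xi_{b'}=\xi_b+1}R\mathrm{pr}_*\mathrm{Hom}(U_b,U_{b'}\otimes L).$$

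**Proposition 4.2.** *Let $c$ be generic, and let $(c,s)$ lie on no wall for $\kappa$ and satisfy (6). Then for an invariant class $f$,*
$$\int_{\mathcal C(\kappa)}f=\sum_\Pi\mathrm{JK}^\prec_\eta\int_{Z_\Pi}\frac{f}{\mathrm{eu}(N^\kappa_\Pi)}.\tag{7}$$

*Proof.* By Lemma 2.2(1), a term vanishes unless $\eta_S\leq0$ for every upper set $S$ of $\prec$. This bounds the largest slope in each level from above. Since the degree of each level is fixed, the sum is finite, locally uniformly in $(c,s)$.

If there is only one level, the top block of a nontrivial splitting has $\eta_b>0$. Only the trivial splitting then contributes, and (7) holds.

In general, we use induction on the rank. Let $l_0$ be the highest level, and increase all $s_l$ with $l\ge l_0$ at the same rate. Eventually the subchain $E_{l_0}$ destabilizes every chain, and the set $S$ of blocks of level $l_0$ has $\eta_S>0$. Both sides of (7) are then zero. The length of this path does not depend on $L$.

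We may assume that (6) holds along the whole path. Indeed, for an effective divisor $D'$, the space $\mathcal C(\kappa)$ is the transversal zero locus of the restriction of the chain maps to $D'$ in the corresponding space for $L(D')$. Replacing $L$ by $L(D')$, and multiplying $f$ by the Euler class of the bundle of such restrictions, changes neither side of (7). After a small perturbation of $(c,s)$, we may also assume that the path meets the walls one at a time.

It remains to compare the jumps. The spaces $Z_\Pi$ and the orders $\prec$ are constant along the path. By Lemma 2.2(2), the right-hand side of (7) jumps by
$$\sum_{\kappa',\kappa''}\ \sum_{\Pi',\Pi''}\mathrm{JK}^\prec_{\eta'}\mathrm{JK}^\prec_{\eta''}\int_{Z_{\Pi'}\times Z_{\Pi''}}\frac{1}{\mathrm{eu}(N^{\kappa'}_{\Pi'})\,\mathrm{eu}(N^{\kappa''}_{\Pi''})}\operatorname{Res}_v\frac{f(v)}{\mathrm{eu}(N'e^v)\,\mathrm{eu}(N''e^{-v})}.$$
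Here $\Pi'$ and $\Pi''$ run over the splittings of $\kappa'$ and $\kappa''$, and $N',N''$ are expressed in tautological classes by Grothendieck–Riemann–Roch.

Twisting one of the two chains translates $v$, which does not affect the residue. Hence, in each degree, the residue is a sum of products of invariant classes for $\kappa'$ and $\kappa''$. By the inductive hypothesis, the jump is the one given in Lemma 4.1. ∎

### 4.3. Integrals over Higgs moduli spaces

**Proposition 4.3.** *The left-hand side of (4) equals $\mathcal T(f\widehat\beta)$.*

*Proof.* For a splitting $\Pi$ of $t_0$, write
$$\int_{Z_\Pi}f\,e^{-\langle a^1,x^1\rangle}\Omega_\Pi=R_\Pi(z)\,e^{-\langle\eta,z\rangle}.$$
Here $R_\Pi$ is rational in $z$ and polynomial in $a^1$, and $\eta_b=\operatorname{rk}b\cdot(\mu(b)-d/r)$, with the slope calculated using $a$. Since $a$ and $c$ lie in one chamber, the numbers $\eta_S$ have the same signs as when they are calculated using $c$.

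The map $a^1\mapsto\eta$ is a submersion. Lemma 2.2(3) thus shows that $\mathcal T_\Pi(f\widehat\beta)$ is the integral against $\beta$ of
$$\sum_{\xi\in\mathbb Z^\Pi/\mathbb Z}\mathrm{JK}^\prec_\eta\big(R_\Pi(z-\tau\xi)\,e^{-\langle\eta,z-\tau\xi\rangle}\big).\tag{8}$$

Only finitely many pairs $(\Pi,\xi)$ contribute. Indeed, suppose that the slopes in a proper nonempty subset $S\subset\Pi$ exceed all the others by more than $\deg L+n$, and let $b\in S$, $b'\notin S$. Then $\mathrm{Hom}(E_b,E_{b'}\otimes L)=0$, so the corresponding part of $-W$ is a vector bundle. Hence $R_\Pi$ has no pole on $\tau+z_{b'}-z_b=0$. Any remaining pole through $-\tau\xi$ which joins $b$ and $b'$ has $b\succ b'$. Since $\eta_S>0$, every term of (8) vanishes by Lemma 2.2(1). There are only finitely many splittings without such a gap.

On the other hand, the $\mathbb C^*$-fixed locus of $M_L(c)$ consists of the stable chains with $s=0$ and the given determinant [Si]. Their types $\kappa$ have sum $t_0$ and are taken up to a shift of the levels. On this locus, $U=\bigoplus U_le^{-l\tau}$. The normal bundle $N$ is the part of $W-R\mathrm{pr}_*\mathrm{ParEnd}_0U$ of nonzero weight, and $1/\mathrm{eu}(N)$ is an invariant class.

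Apply (7) to $[\det]fe^{\omega_a}/\mathrm{eu}(N)$. After $z$ is replaced by $z-\tau\xi$, the class $N_\Pi+W$ on $Z_\Pi$ becomes $N^\kappa_\Pi+N$. The resulting terms, summed over all $\kappa$, are therefore those of (8), summed over all $\Pi$. ∎

### 4.4. Independence of the weights

We now vary $c$, keeping $a^2,\dots,a^n$ fixed.

**Proposition 4.4.** *The functional $\mathcal T$ does not depend on the generic $c\in\mathfrak a^n$.*

*Proof.* Let $c$ cross one of the hyperplanes of §2.1 at a general point. Consider a pair of types $b',b''$ defining it, with $\mu(b')<\mu(b'')$ on the side $-$. Each term of $\mathcal T$ that changes is of one of the following two kinds, for a unique such pair.

* The splitting $\Pi$ contains the block $b'+b''$, and the space $P(b'+b'')$ changes.
* The splitting $\Pi'$ contains both $b'$ and $b''$, and the contour changes.

Merging $b'$ and $b''$ is a bijection $\Pi'\mapsto\Pi$ between the two kinds. Put $v=z_{b'}-z_{b''}$ and
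$$X=\int_{\nu+\mathrm iV_\Pi}\operatorname{Res}_{v=0}\int_{Z_{\Pi'}}F\,\Omega_{\Pi'}\,dz.$$

In $\mathcal T_\Pi$, integrate first over $z$ and over the other factors of $Z_\Pi$. The result is an invariant class on $P(b'+b'')$, and Lemma 4.1 for chains with one level gives $\mathcal T^-_\Pi-\mathcal T^+_\Pi=X$.

In $\mathcal T_{\Pi'}$, the contour has $\mathrm{Re}\,v<0$ on the side $-$ and $\mathrm{Re}\,v>0$ on the side $+$. Cauchy's theorem gives $\mathcal T^-_{\Pi'}-\mathcal T^+_{\Pi'}=-X$.

The two jumps cancel, and Lemma 3.5 allows us to sum over all pairs. ∎

## 5. Symmetry

### 5.1. The Weyl group

**Proposition 5.1.** *For $w\in S_r$ we have $\mathcal T(wF)=\operatorname{sgn}(w)\mathcal T(F)$.*

*Proof.* It suffices to treat $w=(i,i+1)$. Every hyperplane of §2.1 involves $c^2$, so none of them contains the facet $c^1_i=c^1_{i+1}$; this is where we use $n\ge2$. By Proposition 4.4, we may take $c$ close to a point of this facet lying on none of these hyperplanes.

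Up to a factor which does not involve the flags at $p_1$, the class $\mathrm{eu}(N_\Pi)$ is the product of the differences $x^1_k-x^1_j$ over the labels $j<k$ in different blocks.

Suppose that $i$ and $i+1$ lie in one block $b$. Forgetting the step between them makes $P(b)$ a $\mathbb P^1$-bundle. The class $\Omega_\Pi$ and all generators of $\mathcal A$ other than $x^1$ are pulled back from its base. Integration over the fibre sends $F$ to $(F-wF)/(x^1_{i+1}-x^1_i)$, so $\mathcal T_\Pi(wF)=-\mathcal T_\Pi(F)$.

Otherwise, exchanging the two labels gives a splitting $w\Pi$ with the same moduli spaces and the same order of slopes. Only the factor $x^1_{i+1}-x^1_i$ of $\mathrm{eu}(N_\Pi)$ is affected, and it changes sign. Hence $\mathcal T_{w\Pi}(wF)=-\mathcal T_\Pi(F)$. ∎

### 5.2. Hecke correspondence

**Proposition 5.2.** *For $\gamma\in\Lambda$ we have $\mathcal T(\mathsf S_\gamma F)=\mathcal T(F)$.*

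*Proof.* We write $\mathcal T_d$ to indicate the degree, and $1_j$ for the basis vectors of $\mathbb Z^r$.

In each splitting, replace the bundle carrying the label $r$ at $p_1$ by the kernel of its map to the top flag quotient at $p_1$. This line becomes the bottom step of the new flag. Relabel cyclically, and use the weights
$$(c^1_r+1,c^1_1,\dots,c^1_{r-1})-\tfrac1r(1,\dots,1)\in\mathfrak a.$$
This Hecke transformation (cf. [ST]) is a bijection from the splittings of degree $d$ to those of degree $d-1$. It identifies the spaces $Z_\Pi$, preserves the sheaves $\mathrm{ParHom}$ and the class $[\det]$, and lowers all slopes by $1/r$. It permutes the coordinates of $x^1$ cyclically, and changes $\operatorname{ch}U$ as in Lemma 3.4 with $\gamma=-1_r$.

Using Propositions 4.4 and 5.1, we obtain
$$\mathcal T_d(\mathsf S_{-1_r}F)=(-1)^{r-1}\mathcal T_{d-1}(F).$$
Conjugating by a permutation, we may replace $1_r$ by any $1_j$. Thus $\mathcal T_d\circ\mathsf S_{-1_j}$ does not depend on $j$, and the vectors $1_j-1_k$ generate $\Lambda$. ∎

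### 5.3. Symmetries in the Bethe sum

**Lemma 5.3.** *Propositions 5.1 and 5.2 also hold for $\mathcal B$.*

*Proof.* Permuting $x^1$ in $F$ permutes $x$ and $\delta$ simultaneously in $\Phi^L_F$, and multiplies it by the sign coming from $\Delta(x)$. The phase in $\mathrm{ev}_\lambda$ is $S_r$-invariant, since $\lambda_{ij}\in\mathbb Z$. This gives the first symmetry.

For the second, note that
$$\Phi^L_{\mathsf S_\gamma F}(x,\delta)=e^{-\langle\gamma,y\rangle}\Phi^L_F(x,\delta+\gamma),\qquad(\partial_y+\gamma)^m\circ e^{-\langle\gamma,y\rangle}=e^{-\langle\gamma,y\rangle}\circ\partial_y^m,$$
and that $e^{-\langle\gamma,y\rangle}=1$ at $y=2\pi\mathrm i\lambda$. ∎

## 6. Proof of Theorem 3.1 and an application

### 6.1. Proof of Theorem 3.1

By §3.2 and Proposition 4.3, it suffices to prove that $\mathcal T=\mathcal B$.

**Lemma 6.1.** *For $f\in\mathcal A$ there is an $N$ such that $\mathcal T(f\Delta^NG)=\mathcal B(f\Delta^NG)$ for all $G\in\mathcal G$.*

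*Proof.* Let $F=f\Delta^NG$. If a block has rank at least 2, then $\Delta(x^1)$ has a nilpotent factor on $Z_\Pi$. The dimensions of the $Z_\Pi$ are bounded, so for large $N$ only the splittings into line bundles contribute.

Number the blocks of such a splitting by their labels at $p_1$. The splitting is then given by permutations $w_2,\dots,w_n$ and degrees $d_1,\dots,d_r$ with sum $d$. Let $\delta$ be the projection of $(d_1,\dots,d_r)$ to $V$. The class $[\det]$ cuts $Z_\Pi$ down to a translate of $\mathrm{Jac}_T$, on which $f$ becomes $f^{ab}(x,\delta,w)$ with $x=z$.

Put $\theta_{ij}=\sum_{s\le g}(\zeta_s)_{ij}(\zeta_{s+g})_{ij}$. By Grothendieck–Riemann–Roch, the index bundle of $\mathrm{Hom}(U_j,U_i)$, twisted by a line bundle of degree $e$ on $C$ and given the weight $v$, has Euler class
$$v^{\,d_i-d_j+e+1-g}\exp(-\theta_{ij}/v).$$
In $N_\Pi$, the exponentials for $(i,j)$ and $(j,i)$ cancel, and $\prod_{i\neq j} x_{ij}^{d_i-d_j}=(-1)^{(r-1)d}$. The factors coming from $W$ combine with $e^{-Q_{(2)}}=e^{\theta(1)-\langle\delta,x\rangle}$ to give $e^{\theta(\mathsf H)-\langle\delta,y\rangle}$ times a power of $\mathsf E$. Therefore
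$$\mathcal T(F)=(-1)^{(r-1)d}\sum_\delta\int_{\mathrm iV}\Phi^L_F(x,\delta)\,e^{-\langle\delta,y(x)\rangle}dx.$$
We moved the contour to $\mathrm iV$, which is possible since $\Phi^L_F$ is holomorphic there for large $N$.

Change variables from $x$ to $y$, which introduces the factor $1/\det\mathsf H$, and integrate by parts to replace $\delta$ by $\partial_y$. The vector $\delta$ runs over the projection of $d\,1_r+\Lambda$. Hence the Poisson summation formula gives
$$\mathcal T(F)=\sum_{\lambda\in\Lambda^*}\mathrm{ev}_\lambda\Phi^L_F,$$
since $(-1)^{(r-1)d}e^{-2\pi\mathrm id\lambda_r}=e^{-2\pi\mathrm id(\lambda-\rho)_r}$. For large $N$, the terms with $\Delta(\lambda)=0$ vanish. ∎

Set $\Theta=\mathcal T-\mathcal B$. Polynomials in $x^1$ can be absorbed into $G$, so it suffices to show that $\Theta(fG)=0$ when $f$ does not involve $x^1$. We use induction on the degree of $f$ in the generators $q_{(2)}$.

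The element $\sigma_\gamma f-f$ has lower degree, and it is zero if $f$ has degree zero. Proposition 5.2, Lemma 5.3 and the inductive hypothesis thus give
$$\Theta\big(f\,e^{-\langle\gamma,y\rangle}G\big)=\Theta(fG),\qquad\gamma\in\Lambda.$$
Consequently the distribution
$$\vartheta(\beta)=\Theta\big(f\cdot(\widehat\beta\circ y)\big)$$
on $V$ is $\Lambda$-periodic, and it has a Fourier series $\sum_{\lambda\in\Lambda^*}\vartheta_\lambda e^{2\pi\mathrm i\langle\lambda,a\rangle}$.

By Lemmas 2.1(2) and 6.1, $\vartheta$ is annihilated by the differential operator $\Delta(\partial)^N$. Hence $\vartheta_\lambda=0$ when $\Delta(\lambda)\ne0$. By Proposition 5.1 and Lemma 5.3, $\vartheta$ is anti-invariant under $S_r$. Hence $\vartheta_\lambda=0$ when $\lambda$ is fixed by a transposition, that is, when $\Delta(\lambda)=0$.

Thus $\vartheta=0$, and Lemma 2.1 gives $\Theta(fG)=0$ for all $G$. This proves Proposition 3.3, and with it Theorem 3.1. ∎

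### 6.2. Dependence on the degree

Let $n=0$ and $g\geq2$, and denote the volume (2) by $\mathrm{Vol}_d(\tau)$. The degree enters only through a phase, which equals 1 for $\lambda=\rho$. This allows us to find the exact order to which the volume is independent of $d$.

**Corollary 6.2.** *Let $0<d,d'<r$ be prime to $r$, and let $B_N$ be the Bernoulli polynomial of degree $N=4(r-1)(g-1)$. There are nonzero constants $C_0,C_1$, depending only on $r$ and $g$, such that as $\tau\to0$,*
$$\mathrm{Vol}_d(\tau)\sim C_0\,\tau^{-(r^2-1)(g-1)},$$
$$\tau^{(r-1)^2(g-1)}\big(\mathrm{Vol}_d(\tau)-\mathrm{Vol}_{d'}(\tau)\big)\to C_1\big(B_N(d/r)-B_N(d'/r)\big).$$
*The last limit vanishes only if $d'\equiv\pm d \pmod r$.*

*Proof.* Put $\nu=\lambda-\rho$ and $v=u-2\pi\nu$. The vector $u$ is strictly decreasing, and (1) becomes
$$v_i=2\sum_{j\ne i}\arctan(\tau/u_{ij}).$$
Hence $\langle v,\nu\rangle\ge0$ and $|v|^2\le\langle v,u\rangle\le r(r-1)\tau$. Pairing $v$ with $\rho$ gives $\arctan(\tau/u_{ij})=O(\sqrt\tau)$. Thus, for small $\tau$ and uniformly in $\nu$,
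$$u_{ij}\ge\mathrm{const}\cdot(\sqrt\tau+\nu_{ij})\qquad(i<j),$$
and $\mathsf G_\lambda$ is bounded.

Let $r_1,\dots,r_m$ be the multiplicities of the coordinates of $\nu$. The absolute value of the corresponding term of (2) is then bounded by a uniform constant times
$$\Big(\tau^{1-\sum r_b^2}\prod_{\nu_{ij}>0}\nu_{ij}^{-4}\Big)^{g-1}.\tag{9}$$

Any limit point $w$ of $v/\sqrt\tau$ solves $w_i=2\sum1/w_{ij}$, the sum being over the $j\ne i$ with $\nu_j=\nu_i$. By strict convexity, this system has only one solution which is decreasing on each such group of indices. The ratio of the absolute value of the term to (9) therefore has a positive limit, depending only on the unordered multiplicities.

The term $\nu=0$ gives the first statement, and it cancels in the difference. The next largest order occurs for the multiplicities $(1,r-1)$ and $(r-1,1)$. By dominated convergence, these contribute a positive multiple of
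$$\tau^{-(r-1)^2(g-1)}\sum_{k\ge1}\frac{\cos(2\pi kd/r)}{k^N}.$$
This series is a nonzero multiple of $B_N(d/r)$. Finally, $B_N$ is symmetric about $\frac12$ and strictly monotone on $[0,\frac12]$. ∎

## References

[AGP] J. E. Andersen, S. Gukov, D. Pei, *The Verlinde formula for Higgs bundles*, arXiv:1608.01761.

[BV] M. Brion, M. Vergne, *Arrangement of hyperplanes I: rational functions and Jeffrey–Kirwan residue*, Ann. Sci. École Norm. Sup. 32 (1999).

[CHS] S. M. Chiarello, T. Hausel, A. Szenes, *An enumerative approach to P=W*, arXiv:2002.08929.

[EG] G. Ellingsrud, L. Göttsche, *Variation of moduli spaces and Donaldson invariants under change of polarization*, J. Reine Angew. Math. 467 (1995).

[GP] S. Gukov, D. Pei, *Equivariant Verlinde formula from fivebranes and vortices*, Comm. Math. Phys. 355 (2017).

[GS] A. Gerasimov, S. Shatashvili, *Higgs bundles, gauge theories and quantum groups*, Comm. Math. Phys. 277 (2008).

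[HL] D. Halpern-Leistner, *The equivariant Verlinde formula on the moduli of Higgs bundles*, arXiv:1608.01754.

[HP] T. Hausel, N. Proudfoot, *Abelianization for hyperkähler quotients*, Topology 44 (2005).

[JK] L. Jeffrey, F. Kirwan, *Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface*, Ann. of Math. 148 (1998).

[Ma] E. Markman, *Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces*, J. Reine Angew. Math. 544 (2002).

[Me] E. Meinrenken, *Witten's formulas for intersection pairings on moduli spaces of flat G-bundles*, Adv. Math. 197 (2005).

[MNS] G. Moore, N. Nekrasov, S. Shatashvili, *Integrating over Higgs branches*, Comm. Math. Phys. 209 (2000); hep-th/9712241.

[MS] V. B. Mehta, C. S. Seshadri, *Moduli of vector bundles on curves with parabolic structures*, Math. Ann. 248 (1980).

[NS] N. Nekrasov, S. Shatashvili, *Bethe/Gauge correspondence on curved spaces*, arXiv:1405.6046.

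[Si] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[ST] A. Szenes, O. Trapeznikova, *The parabolic Verlinde formula: iterated residues and wall-crossings*, Geom. Topol. 28 (2024).

[T1] O. Trapeznikova, *Tautological bundles on parabolic moduli spaces: Euler characteristics and Hecke correspondences*, arXiv preprint (2022).

[T2] O. Trapeznikova, *Residue formulas for equivariant Euler characteristics on parabolic SL₂- and SL₃-Higgs moduli spaces*, arXiv:2611.39075.

[Th] M. Thaddeus, *Stable pairs, linear systems and the Verlinde formula*, Invent. Math. 117 (1994).

[TW] C. Teleman, C. Woodward, *The index formula for the moduli of G-bundles on a curve*, Ann. of Math. 170 (2009).

[W] E. Witten, *Two dimensional gauge theories revisited*, J. Geom. Phys. 9 (1992).

[Y] K. Yokogawa, *Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves*, J. Math. Kyoto Univ. 33 (1993); *Infinitesimal deformation of parabolic Higgs sheaves*, Internat. J. Math. 6 (1995).

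[YY] C. N. Yang, C. P. Yang, *Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction*, J. Math. Phys. 10 (1969).
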